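# GUERRA'S RELATION IMPLIES ULTRAMETRICITY IN GAUSSIAN SPIN GLASSES

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Ising spin glasses with Gaussian couplings, including the unperturbed Edwards–Anderson model in any dimension. We show that Guerra's relation for the sample-to-sample fluctuations of $P_J(q)$ holds as an inequality at every size and temperature. We then show that the error in the three-replica relation controls all the Ghirlanda–Guerra identities. As a consequence, the overlaps have the full ultrametric structure of the mean field solution if and only if one non-negative number, computed from $P_J(q)$, tends to zero. We do not prove that it does so in three dimensions. Two appendices contain an analytic lemma and two examples.

## 1 Introduction

The mean field theory of spin glasses makes two characteristic predictions about a broken phase.

- The overlap distribution fluctuates from sample to sample according to Guerra's relation,
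$$\overline{P_J(q_1)P_J(q_2)}=\tfrac13P(q_1)\delta(q_1-q_2)+\tfrac23P(q_1)P(q_2).\tag{1}$$
 In zero field, $q$ in this formula is the absolute value of the overlap.
- The states are organized in an ultrametric tree.

Marinari, Parisi and Ruiz-Lorenzo [1] reviewed the numerical evidence for both predictions in finite dimensions. Moments of (1) are easy to measure and agree well with the data. Ultrametricity is much harder to test, and the evidence in $D=3$ was preliminary. They note that, given Guerra's relations, an ultrametric phase space must be of the mean field type. Ultrametricity itself remains a separate hypothesis.

Our goal is to remove that hypothesis. For Gaussian couplings we prove three results.

- **One half of (1) is always true.** The sample-to-sample variance of any function of the overlap is at most one third of its total variance (Theorem 1).
- **The first identity controls all the others.** The three-replica relation bounds the error in the Ghirlanda–Guerra identity for any number of replicas, with a constant independent of the system (Theorem 2).
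- **Relation (1) implies ultrametricity.** It is enough that it holds asymptotically for the single observable $e^{q^2}$. The law of all the absolute overlaps is then that of a Ruelle cascade (Theorem 3).

No perturbation is added to the Hamiltonian, and no average over the temperature is taken.

Section 2 describes earlier work and section 3 gives the definitions. Section 4 collects the tools. We treat three and four replicas in section 5, many replicas in section 6 and ultrametricity in section 7. In section 8 we return to the finite dimensional model.

Several questions remain open. We do not prove that there is a transition, that $P(q)$ is non-trivial, or that (1) holds for the site overlap of the unperturbed model. We do not know whether $q^2$ can replace $e^{q^2}$ in Theorem 3. A uniform field is not covered, and Theorem 1 is false for $\pm J$ couplings.

## 2 History

Guerra [2] derived the first sum rules, and Ghirlanda and Guerra [3] extended them to any number of replicas. Iñiguez, Parisi and Ruiz-Lorenzo [4] obtained the mean field law of three overlaps by assuming ultrametricity in addition. Parisi and Ricci-Tersenghi [5] argued that overlap equivalence can replace that assumption.

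Panchenko [6] proved ultrametricity from the complete family of identities, that is, for every number of replicas, every test function and every function of the overlap. In fixed finite dimension this family has been obtained by adding perturbations to the Hamiltonian [7]. Without perturbations, the identities linear in the link overlap were proved in [8] on average over the temperature. Recently Aronow, Lopatto, Marinari and Parisi [9] obtained the complete family for local overlaps in the limit $D\to\infty$.

On the numerical side, the ratio $G$ of sample-to-sample to total variance was introduced in [10]. Ritort and Sales [11] argued that $G\to1/3$ as $T\to0$ in a finite system. Simulations in $D=3$ and $4$ suggest that $G$ tends to $1/3$ in the whole cold phase [12]. The Janus collaboration [13] tested (1) and ultrametricity as separate properties, for $\pm J$ couplings.

Our starting point is that Gaussian disorder remains log-concave after conditioning on replicas. This observation is not ours: it is used, with the Brascamp–Lieb inequality [14], in [9, 15, 16]. The closest result is that of Franz, Parisi and Ricci-Tersenghi [16], who bound the total variance of $q^2$ by twice its thermal variance, which means $G\le1/2$. We improve this to the optimal $G\le1/3$. The main new step is to keep the remainder in the Brascamp–Lieb inequality and use it to recover the higher identities.

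## 3 Definitions

We take spins $\sigma_i=\pm1$ on a finite set of $V$ sites, with
$$H(\sigma)=-\sum_XJ_X\sigma_X,\qquad \sigma_X=\prod_{i\in X}\sigma_i .$$
Here $X$ runs over a finite list of subsets, and the $J_X$ are independent centered Gaussian variables with arbitrary variances. This includes the Edwards–Anderson model with free, periodic or fixed boundary conditions, with or without a centered Gaussian field.

We write $-\beta H(\sigma)=z\cdot b(\sigma)$, where $z$ is a standard Gaussian vector and $b_X(\sigma)$ is a constant times $\sigma_X$. The partition function is $Z(z)$. Replicas $\sigma^1,\sigma^2,\dots$ are independent Gibbs samples in the same disorder. The thermal average is $\langle\cdot\rangle$, and $E=\overline{\langle\cdot\rangle}$ is the total average.

For any function $f$ of one configuration we put $f_{ab}=f(\sigma^a\sigma^b)$, where the product is taken site by site. The site overlap $q_{ab}=V^{-1}\sum_i\sigma_i^a\sigma_i^b$ is an example.

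The gauge transformation $\sigma^a\to\varepsilon\sigma^a$, $z_X\to\varepsilon_Xz_X$ preserves the joint law and all the products $\sigma^a\sigma^b$. These products are therefore jointly independent of $\sigma^1$.

We call $K$ an *overlap kernel* if $K(\sigma\tau)=x(\sigma)\cdot x(\tau)$ for some unit vectors $x(\sigma)$. Examples are $q$, $q^2$, the square of a box overlap, and the link overlap
$$Q_{ab}=\frac1{N_b}\sum_{\langle ij\rangle}\sigma_i^a\sigma_j^a\sigma_i^b\sigma_j^b ,$$
where $N_b$ is the number of bonds.

The three-replica and four-replica *defects* are
$$\Delta_3(f)=Ef_{12}^2+(Ef_{12})^2-2Ef_{12}f_{13},\tag{2}$$
$$\Delta_4(f)=Ef_{12}^2+2(Ef_{12})^2-3Ef_{12}f_{34}.\tag{3}$$
Both are unchanged when a constant is added to $f$. Relation (1) says that $\Delta_4$ vanishes on functions of the overlap. The two sum rules discussed in section 5.3 of [1] are $\Delta_4(q^2)=0$ and $\Delta_3(q^2)=0$. When $f$ is not constant,
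$$G(f)\equiv\frac{\overline{\langle f_{12}\rangle^2}-(Ef_{12})^2}{\operatorname{Var}f_{12}}=\frac13-\frac{\Delta_4(f)}{3\operatorname{Var}f_{12}} .$$

## 4 A Short Theoretical Review

### 4.1 Results from Mean Field Theory

An infinite array $(R_{ab})$ satisfies the Ghirlanda–Guerra identities if
$$nE\,F\psi(R_{1,n+1})=EF\;E\psi(R_{12})+\sum_{l=2}^nE\,F\psi(R_{1l})\tag{4}$$
for all $n\ge2$, all bounded measurable $\psi$, and all bounded measurable functions $F$ of the overlaps among the first $n$ replicas.

We use the following theorem, which combines the Dovbysh–Sudakov representation with Panchenko's result ([6] and [17, chapters 1 and 2]).

*Let $(R_{ab})$ be a random positive semidefinite array with unit diagonal, whose law is invariant under finite permutations of the replicas. If it satisfies (4), then $R_{23}\ge\min(R_{12},R_{13})$ almost surely. Its law is determined by the law $\zeta$ of $R_{12}$, and is that of the Ruelle cascade with overlap distribution $\zeta$.*

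Conversely, Ruelle cascades satisfy (4). We include among them the weak limits of cascades with finitely many levels.

### 4.2 Conditioning on Replicas

Given $\sigma^1,\dots,\sigma^n$, the law $\nu$ of the disorder has density proportional to $e^{-U}$, where
$$U(z)=\tfrac12|z|^2-z\cdot\sum_{l=1}^nb(\sigma^l)+n\log Z(z),\qquad \nabla^2U=I+n\operatorname{Cov}_\tau(b).\tag{5}$$
The index $\tau$ denotes thermal fluctuations of one further replica $\tau$. We write $\mathcal L=-\sum_X\partial_X^2+\nabla U\cdot\nabla$.

Let $u(\tau)$ be any function. It may depend on $\sigma^1,\dots,\sigma^n$ but not on $z$. Define the quadratic form
$$\alpha_n(u)=\nu\big(\operatorname{Var}_\tau u\big)-n\operatorname{Var}_\nu\langle u\rangle .$$

**Lemma 1.** *There are smooth compactly supported functions $\phi_k(z)$ such that $\mathcal L\phi_k\to\langle u\rangle-\nu\langle u\rangle$ in $L^2(\nu)$ and*
$$\limsup_k\ \nu\Big(\operatorname{Var}_\tau\big(u-n\nabla\phi_k\cdot b\big)\Big)\le\alpha_n(u).\tag{6}$$
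*In particular $\alpha_n\ge0$.*

The proof is in Appendix 1. Positivity is a case of the Brascamp–Lieb inequality. The stronger statement (6) says that, when $\alpha_n(u)$ is small, the thermal fluctuations of $u$ can be reproduced by a displacement of the couplings.

We put $a_n(u)=E\alpha_n(u)$. Both $\sqrt{\alpha_n}$ and $\sqrt{a_n}$ are seminorms. We write $f_{l\tau}$ for the function $\tau\mapsto f(\sigma^l\tau)$, and $h_l=\langle f_{l\tau}\rangle$ for its thermal average.

By gauge invariance $E[h_1\mid\sigma^1]=Ef_{12}$, and $\alpha_1(f_{1\tau})$ does not depend on $\sigma^1$. Since $Eh_1^2=Ef_{12}f_{13}$,
$$\alpha_1(f_{1\tau})=\big(Ef_{12}^2-Eh_1^2\big)-\big(Eh_1^2-(Ef_{12})^2\big)=\Delta_3(f).\tag{7}$$

## 5 Three and Four Replicas

We first show that the two sum rules can fail in only one direction, and that they fail by comparable amounts.

**Theorem 1.** *For every system of section 3, every temperature and every $f$,*
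$$0\le\tfrac1{20}\Delta_3(f)\le\Delta_4(f)\le2\Delta_3(f).$$
*In particular $G(f)\le1/3$.*

*Proof.* We work with functions satisfying $Ef_{12}=0$, with scalar product $(f,f')=Ef_{12}f'_{12}$. Define symmetric operators by
$$(f,\mathsf Af')=Ef_{12}f'_{13},\qquad(f,\mathsf Bf')=Ef_{12}f'_{34}.$$
Then $(f,\mathsf Af)=Eh_1^2$ and $(f,\mathsf Bf)=Eh_1h_2=\overline{\langle h_1\rangle^2}$, so $0\le\mathsf B\le\mathsf A$. The defects are
$$\Delta_3(f)=(f,(1-2\mathsf A)f),\qquad\Delta_4(f)=(f,(1-3\mathsf B)f).$$
Equation (7) and Lemma 1 give $\Delta_3\ge0$, that is, $\mathsf A\le1/2$.

Now condition on two replicas. Gauge invariance and the exchange of replicas 1 and 2 give
$$E[h_1\mid\sigma^1,\sigma^2]=E[h_2\mid\sigma^1,\sigma^2]=(\mathsf Af)_{12}.$$
For $u=f_{1\tau}$ the mean thermal variance is $(f,(1-\mathsf A)f)$, and the mean of $\operatorname{Var}_\nu\langle u\rangle$ is $(f,(\mathsf A-\mathsf A^2)f)$. For $u=f_{1\tau}+f_{2\tau}$ the same quantities are $2(f,(1-\mathsf B)f)$ and $(f,(2\mathsf A+2\mathsf B-4\mathsf A^2)f)$. Therefore
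$$a_2(f_{1\tau})=(f,(1-\mathsf A)(1-2\mathsf A)f),\tag{8}$$
$$\Delta_4(f)=\tfrac12a_2(f_{1\tau}+f_{2\tau})+2\,(f,\mathsf A(1-2\mathsf A)f).\tag{9}$$
Both terms in (9) are non-negative, so $\Delta_4\ge0$. The triangle inequality gives $a_2(f_{1\tau}+f_{2\tau})\le4a_2(f_{1\tau})$. Inserting (8) in (9) then gives $\Delta_4\le2\Delta_3$.

For the lower bound write $f=f^++f^-$, where $f^+$ is the component on the eigenvalues of $\mathsf A$ larger than $1/4$. By (9),
$$\Delta_3(f^+)\le4(f,\mathsf A(1-2\mathsf A)f)\le2\Delta_4(f).$$
Hence $\Delta_4(f^+)\le4\Delta_4(f)$. Since $\sqrt{\Delta_4}$ is a seminorm, $\Delta_4(f^-)\le9\Delta_4(f)$.

On the remaining eigenvalues $1-3\mathsf A\ge\frac12(1-2\mathsf A)$. Using $\mathsf B\le\mathsf A$ we obtain
$$\Delta_3(f^-)\le2\Delta_4(f^-)\le18\Delta_4(f).$$
Finally $\Delta_3(f)=\Delta_3(f^+)+\Delta_3(f^-)\le20\Delta_4(f)$. ∎

The proof also shows that $\sqrt{\Delta_3}$ is a seminorm and that $\Delta_3(f)\le\operatorname{Var}f_{12}$. Appendix 2 shows that the constant $1/3$ is optimal.

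## 6 Many Replicas

The identities (4) form an infinite hierarchy. We now show that for Gaussian disorder its first member controls the rest. Let
$$W_n=E\Big[\,nf_{1,n+1}-Ef_{12}-\sum_{l=2}^nf_{1l}\ \Big|\ \sigma^1,\dots,\sigma^n\Big].$$

**Theorem 2.** *For every $f$ and $n\ge1$ we have $EW_n^2\le(n-1)\Delta_3(f)$. Equivalently, for every function $F$ of $\sigma^1,\dots,\sigma^n$,*
$$\Big|\,nE\,Ff_{1,n+1}-EF\,Ef_{12}-\sum_{l=2}^nE\,Ff_{1l}\Big|\le\sqrt{(n-1)\,\Delta_3(f)\,EF^2}.\tag{10}$$

*Proof.* Assume $Ef_{12}=0$. Fix $\sigma^1$, and let $\nu$ be the law of $z$ given this replica alone. Apply Lemma 1, with one conditioned replica, to $u=f_{1\tau}$. Then $\mathcal L\phi_k\to h_1$. Define the residual
$$r_k(\tau)=f_{1\tau}-h_1-\nabla\phi_k\cdot\big(b(\tau)-\langle b\rangle\big).$$
It has zero thermal average, and (6) and (7) give $\limsup_k\nu\langle r_k^2\rangle\le\Delta_3(f)$.

Let $\langle F\rangle$ be the thermal average over $\sigma^2,\dots,\sigma^n$. Its gradient in $z$ is $\langle F\sum_{l=2}^n(b(\sigma^l)-\langle b\rangle)\rangle$. Integration by parts gives
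$$\nu\big(\langle F\rangle\mathcal L\phi_k\big)=\nu\big(\nabla\langle F\rangle\cdot\nabla\phi_k\big)=\nu\Big\langle F\sum_{l=2}^n\big(f_{1l}-h_1-r_k(\sigma^l)\big)\Big\rangle .$$
The left side tends to $\nu\langle Fh_1\rangle$. Rearranging,
$$\nu\Big\langle F\Big(nh_1-\sum_{l=2}^nf_{1l}\Big)\Big\rangle=-\lim_k\ \nu\Big\langle F\sum_{l=2}^nr_k(\sigma^l)\Big\rangle .$$

At fixed $z$ the $r_k(\sigma^l)$ are independent and centered, so their sum has second moment $(n-1)\langle r_k^2\rangle$. By the Cauchy–Schwarz inequality the right side is at most $[(n-1)\Delta_3(f)\,\nu\langle F^2\rangle]^{1/2}$ in absolute value. Averaging over $\sigma^1$ gives (10). The choice $F=W_n$ gives the first statement. ∎

We will also need to compare the forms $a_n$ for different $n$.

**Lemma 2.** *For every $f$ and $n\ge1$,*
$$\frac{\Delta_3(f)}n\le a_n(f_{1\tau})\le\Delta_3(f).$$

*Proof.* Assume $Ef_{12}=0$ and put
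$$v=E\operatorname{Var}_\tau f_{1\tau},\qquad s_n=E\operatorname{Var}(h_1\mid\sigma^1,\dots,\sigma^n).$$
Then $a_n=v-ns_n$, $s_1=Eh_1^2$ and $\Delta_3=v-s_1\ge0$. We may assume $v>0$, since otherwise all these quantities vanish.

Given $z$ and $\sigma^1$, the $f_{1l}$ are independent with mean $h_1$. So for every constant $c$,
$$E\Big(h_1-c\sum_{l=2}^nf_{1l}\Big)^2=\big(1-c(n-1)\big)^2s_1+c^2(n-1)v.\tag{11}$$

For $c=1/n$, the left side equals $s_n+EW_n^2/n^2$ by orthogonality. Theorem 2 then gives
$$n^2s_n\ge s_1+(n-1)v-(n-1)\Delta_3=n(v-\Delta_3),$$
which is the upper bound.

For every $c$, the left side of (11) is at least $s_n$. Minimizing over $c$ gives $s_n\le s_1v/(v+(n-1)s_1)$. Hence
$$a_n\ge\frac{v(v-s_1)}{v+(n-1)s_1}\ge\frac{\Delta_3}n .\qquad∎$$

## 7 Ultrametricity

Throughout this section
$$\varphi(x)=\sum_{p\ge0}c_px^p,\qquad c_0\ge0,\qquad c_p>0\ \text{ for }p\ge1,\qquad\sum_pc_p=1 .$$
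The basic example is $\varphi(x)=e^{x-1}$.

### 7.1 From One Function to All Functions

A small defect for $\varphi(K)$ could come from cancellations between different powers of $K$. We exclude this by writing each power as a combination of the functions $\varphi(K)_{l\tau}$, attached to many replicas $l$, plus a small remainder. The combination is built by the successive projection method of Kaczmarz [18].

**Lemma 3.** *Let $K$ be an overlap kernel and $\delta=\Delta_3(\varphi(K))<1$. For every $p\ge1$,*
$$\Delta_3(K^p)\le\frac6{c_p\log(1/\delta)},\tag{12}$$
*where the right side is zero if $\delta=0$.*

*Proof.* Put $f=\varphi(K)$ and $\Phi(\sigma)=\bigoplus_{j\ge0}\sqrt{c_j}\,x(\sigma)^{\otimes j}$. These are unit vectors in a Hilbert space, and $\Phi(\sigma)\cdot\Phi(\tau)=f(\sigma\tau)$.

Let $Y_1$ be the vector $c_p^{-1/2}x(\sigma^1)^{\otimes p}$, placed in the $p$-th summand. Then $|Y_1|^2=1/c_p$ and $Y_1\cdot\Phi(\tau)=K^p_{1\tau}$. For $l\ge2$ define
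$$t_l=Y_{l-1}\cdot\Phi(\sigma^l),\qquad Y_l=Y_{l-1}-t_l\Phi(\sigma^l).$$
Since $|Y_l|^2=|Y_{l-1}|^2-t_l^2$, we have
$$\sum_{l\ge2}t_l^2\le1/c_p .\tag{13}$$
By construction, for every $n\ge1$,
$$K^p_{1\tau}=\sum_{l=2}^nt_lf_{l\tau}+Y_n\cdot\Phi(\tau).\tag{14}$$
The coefficients $t_2,\dots,t_n$ and the vector $Y_n$ depend only on the first $n$ replicas, so they are constants for the form $\alpha_n$.

For the sum in (14), the triangle and Cauchy–Schwarz inequalities together with (13) give
$$\alpha_n\Big(\sum_{l=2}^nt_lf_{l\tau}\Big)\le\frac1{c_p}\sum_{l=2}^n\alpha_n(f_{l\tau}).$$
By exchangeability and the upper bound in Lemma 2, the average of the right side is at most $(n-1)\delta/c_p$.

For the remainder, $a_n$ is at most the second moment, which is $E(Y_n\cdot\Phi(\sigma^{n+1}))^2=Et_{n+1}^2$. The lower bound in Lemma 2 now yields
$$\frac{\Delta_3(K^p)}n\le a_n(K^p_{1\tau})\le\frac{2(n-1)\delta}{c_p}+2Et_{n+1}^2 .$$
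We sum over $n\le M$ and use (13) again:
$$\Delta_3(K^p)\sum_{n=1}^M\frac1n\le\frac{M(M-1)\delta+2}{c_p}.$$
If $\delta=0$, let $M\to\infty$. Otherwise take $M=\lfloor\delta^{-1/2}\rfloor$. The numerator is then at most 3, and the harmonic sum is at least $\log(M+1)\ge\frac12\log(1/\delta)$. ∎

### 7.2 The Equivalence

**Theorem 3.** *Take any sequence of systems of section 3, each with an overlap kernel $K$. The size, the temperature and the variances may all vary along the sequence. The following statements are equivalent.*

*(a) $\Delta_3(\varphi(K))\to0$.*

*(b) $\Delta_4(\varphi(K))\to0$.*

*(c) Guerra's relation (1) holds asymptotically for the distribution of $K$, when tested against continuous functions.*

*(d) The identities (4) hold asymptotically for the array $(K_{ab})$, for all $n$ and all continuous $F$ and $\psi$.*

*(e) Every limit point of the law of $(K_{ab})$ is the overlap law of a Ruelle cascade. In particular, every limit point is ultrametric.*

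*Proof.* Statements (a) and (b) are equivalent by Theorem 1.

Assume (a). By Lemma 3 and the triangle inequality, $\Delta_3(\psi(K))\to0$ for every polynomial $\psi$. Since $\sqrt{\Delta_3(\psi(K))}\le\sup|\psi|$, this extends to all continuous $\psi$ on $[-1,1]$. Theorem 2 now gives (d).

Theorem 1 also gives $\Delta_4(\psi(K))\to0$ for all continuous $\psi$. Polarizing this quadratic form gives (1) tested against products $\psi_1\otimes\psi_2$. Their linear span is dense, so (c) follows. Clearly (c) implies (b).

Assume (d). The arrays take values in a compact space. Every limit point is positive semidefinite, has unit diagonal and is invariant under permutations of the replicas. It satisfies (4) for continuous functions. For each $n$ this is an equality of two measures, so it holds for bounded measurable functions as well. The theorem quoted in section 4.1 gives (e).

Finally, (4) with $n=2$, $\psi=\varphi$ and $F=\varphi(R_{12})$ says that $\Delta_3(\varphi)$ vanishes for a cascade. By compactness, (e) implies (a). ∎

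Taking $K=q^2$ gives a statement about a single finite system.

**Corollary.** *For every $\epsilon>0$ there is $\eta>0$, depending only on $\epsilon$, such that every system of section 3 with*
$$\overline{\langle e^{2q^2}\rangle}+2\,\overline{\langle e^{q^2}\rangle}^{\,2}-3\,\overline{\langle e^{q^2}\rangle^2}\le\eta\tag{15}$$
*satisfies*
$$\operatorname{Prob}\Big(|q_{23}|\le\min(|q_{12}|,|q_{13}|)-\epsilon\Big)<\epsilon .$$

*Proof.* The left side of (15) is $e^2\Delta_4(e^{q^2-1})\ge0$. If the claim failed, there would be a sequence satisfying (b) along which this closed event has probability at least $\epsilon$. The event would then have positive probability at a limit point, contradicting (e). ∎

## 8 The Finite Dimensional Model

### 8.1 What a Simulation Has to Measure

The left side of (15) depends only on the functions $P_J(q)$. If it tends to zero in $D=3$ or $D=4$, then the whole mean field tree follows, with whatever $P(q)$ the model has. No triangle statistics or constrained simulations are needed.

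If it does not tend to zero, the sample-to-sample fluctuations are strictly smaller than the mean field ones along a subsequence, and the overlap array does not converge to a cascade.

Theorem 1 also gives exact checks on equilibration. Let $g=\frac12(3-Eq^4/(Eq^2)^2)$ be the Binder parameter and $X_J=\int_{-q}^qP_J(q')\,dq'$. Taking for $f$ first $q^2$ and then an indicator function, we find at every size
$$\frac{\overline{\langle q^2\rangle^2}-\overline{\langle q^2\rangle}^{\,2}}{\overline{\langle q^2\rangle}^{\,2}}\le\frac23(1-g),\qquad\overline{X_J^2}\le\frac13\overline{X_J}+\frac23\overline{X_J}^{\,2}.$$

### 8.2 Cases in Which the Defect Vanishes

Suppose that some of the terms of $H$ form a Gaussian field with covariance $\lambda^2K(\sigma\tau)$, for an overlap kernel $K$. Then
$$\Delta_3(K)\le T^2/\lambda^2 .\tag{16}$$
This is a finite size form of the known linear identities [3, 8, 9]. We include it to connect them with Theorem 3.

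To prove (16), condition on $\sigma^1$. Let $w$ be the projection of $b(\sigma^1)$ on the coordinates of those terms, divided by $\beta^2\lambda^2$. Then $w\cdot b(\tau)=K_{1\tau}$ and $|w|^2=T^2/\lambda^2$. Use the notation of Lemma 2, with $f=K$. Integration by parts and (5) give
$$\nu(w\cdot\nabla U)=0,\qquad\nu(h_1\,w\cdot\nabla U)=v,\qquad\nu\big((w\cdot\nabla U)^2\big)=v+|w|^2 .$$
By the Cauchy–Schwarz inequality $s_1\ge v^2/(v+|w|^2)$. Hence $\Delta_3=v-s_1\le|w|^2$.

The kernel $e^{q^2-1}$ has non-negative coefficients in the monomials $\sigma_X\tau_X$. A field with covariance $\lambda^2e^{q^2-1}$ therefore belongs to our class. Adding it gives (a) for $K=q^2$ at every positive temperature, however slowly $\lambda$ diverges.

In the unperturbed model with couplings of unit variance, (16) gives $\Delta_3(Q)\le T^2/N_b$ for the link overlap. Suppose that overlap equivalence holds in the form
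$$E\big(Q_{12}-\gamma_0-\gamma_1\varphi(q_{12}^2)\big)^2\to0,$$
with fixed $\gamma_0$, fixed $\gamma_1>0$ and $\varphi$ as in section 7. The triangle inequality gives (a), so $|q|$ is asymptotically ultrametric. For this class of functions, this proves the implication proposed in [5].

## Appendix 1: Proof of Lemma 1

We use the $L^2$ method of Hörmander, as applied to log-concave measures in [19, 20]. For smooth compactly supported $\phi$ and smooth $\psi$, integration by parts gives $\nu(\psi\mathcal L\phi)=\nu(\nabla\psi\cdot\nabla\phi)$. Commuting $\nabla$ with $\mathcal L$ and using (5),
$$\nu\big((\mathcal L\phi)^2\big)=\nu\big(\|\nabla^2\phi\|_{HS}^2+\nabla\phi\cdot\nabla^2U\,\nabla\phi\big)\ge n\,\nu\big(\operatorname{Var}_\tau(\nabla\phi\cdot b)\big).\tag{17}$$

The functions $\mathcal L\phi$ are dense among the centered functions of $L^2(\nu)$. Indeed, let $\psi\in L^2(\nu)$ be orthogonal to all of them. By elliptic regularity $\psi$ is smooth and $\mathcal L\psi=0$. Testing against $\chi^2\psi$, with $\chi$ a smooth cutoff, gives
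$$\nu(\chi^2|\nabla\psi|^2)\le4\nu(\psi^2|\nabla\chi|^2).$$
Letting $\chi\to1$ with $\sup|\nabla\chi|\to0$ shows that $\psi$ is constant.

Put $h=\langle u\rangle$ and $s=\operatorname{Var}_\nu h$, and choose $\phi_k$ with $\mathcal L\phi_k\to h-\nu h$. Since $\nabla h=\operatorname{Cov}_\tau(u,b)$,
$$\nu\big(\operatorname{Cov}_\tau(u,\nabla\phi_k\cdot b)\big)=\nu(h\mathcal L\phi_k)\to s .$$
By (17), $\limsup_k n\,\nu(\operatorname{Var}_\tau(\nabla\phi_k\cdot b))\le s$. Expanding the variance in (6), we find that its upper limit is at most
$$\nu(\operatorname{Var}_\tau u)-2ns+ns=\alpha_n(u).\qquad∎$$

## Appendix 2: Two Small Systems

**One Gaussian bond.** For two spins $q^2=(1+Q)/2$. Put $y=\overline{\cosh^{-2}(\beta J)}$. Then $EQ_{12}=EQ_{12}Q_{13}=1-y$, so $\Delta_3(Q)=y^2$ and $\operatorname{Var}Q_{12}=y(2-y)$. Theorem 1 gives
$$\frac13-\frac{2y}{3(2-y)}\le G(q^2)\le\frac13 .$$
Since $y\to0$ as $T\to0$, the constant $1/3$ cannot be improved. This agrees with [11].

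**One $\pm J$ plaquette.** Let $T\to0$. Half of the samples are unfrustrated and have $q^2=1$. The other half have four pairs of ground states, with $\langle q^2\rangle=3/8$ and $\langle q^4\rangle=9/32$. Thus
$$Eq^2=\frac{11}{16},\qquad Eq^4=\frac{41}{64},\qquad\overline{\langle q^2\rangle^2}=\frac{73}{128},$$
and $G(q^2)=25/43>1/3$. Symmetry of the coupling distribution alone is therefore not enough for Theorem 1.
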